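# De Giorgi–Nash–Moser theory for stochastic PDEs with bounded measurable transport noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions of divergence-form parabolic SPDEs with gradient noise are Hölder continuous when the coefficients are only bounded, measurable and stochastically parabolic. The exponent is deterministic, and the estimate holds up to the initial time and up to a Dirichlet boundary. The $p$-th moment of the Hölder norm is bounded for an exponent of order $(\log p)/p$, and this order is optimal. This answers the three open problems listed by Agresti, Sauerbrey and Veraar. We also prove a pathwise Harnack inequality, and $C^{1,\alpha}$ regularity for equations that are nonlinear in the gradient.

## 1. Introduction and results

Let $W^1,W^2,\dots$ be independent Wiener processes with respect to a filtration $(\mathcal F_t)$ satisfying the usual conditions. We study the scalar Itô equation

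$$du=\big[\operatorname{div}(a\nabla u+f)+b\cdot\nabla u+f^0\big]dt+\big[\sigma^k\cdot\nabla u+g^k\big]dW^k,\tag{1}$$

with summation over $k$. The coefficients and free terms are predictable random fields, measurable in $x\in\mathbb R^d$. Write $|\sigma|^2=\sum_k|\sigma^k|^2$ and $\sigma\xi=(\sigma^k\cdot\xi)_k\in\ell^2$. Our only assumption on the coefficients is that, for constants $0<\nu\le\Lambda$,

$$|a|,\ |b|,\ |\sigma|\le\Lambda,\qquad a\xi\cdot\xi-\tfrac12|\sigma\xi|^2\ge\nu|\xi|^2\quad(\xi\in\mathbb R^d).\tag{2}$$

Equation (1) with $f=g=f^0=0$ is called (H).

The basic tool for $L_p$ estimates of such equations is Itô's formula for the $L_p$-norm, proved by Krylov [16] and extended to jump processes by Gyöngy and Wu [12]. We use local forms of it to decide whether the De Giorgi–Nash–Moser theorem holds under (2) alone.

### Previous results

- For $\sigma=0$, Hölder continuity is known [13, 18], as is a Harnack inequality in probability [22].
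- With gradient noise, boundedness was proved by Denis, Matoussi and Stoica [8] under a stronger parabolicity condition, and by Dareiotis and Gerencsér [5] under (2).
- Dareiotis and Gerencsér [6] proved almost sure continuity at each *fixed* point. They also proved a weak Harnack inequality of the form $\mathbb P(\inf u<\varepsilon)\le C|\log\varepsilon|^{-\delta}$.
- Gerencsér [10] proved Hölder continuity up to the boundary of a $C^1$ domain. His hypotheses include $a\in C^{2+}$, $\sigma\in C^{3+}$ and finitely many noises.
- For measurable $a$, the best result is due to Agresti, Sauerbrey and Veraar [1]. They prove Hölder continuity on the torus when $\sigma\in C^{3+}$, with a random exponent and no moment bound.

Section 1.2 of [1] lists three open problems: to remove the regularity of $\sigma$, to obtain a deterministic exponent, and to bound moments of the Hölder norm. The last two are posed even for smooth $\sigma$. Theorem 1 solves all three.

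### Setting

Write $\|X\|_p=(\mathbb E|X|^p)^{1/p}$. For $\mathbf r=(r_1,r_2)$, let $|\cdot|_{\mathbf r}$ be the norm of $L^{r_1}_tL^{r_2}_x$. Suprema, infima and oscillations are essential ones. Space-time Hölder norms use the distance $|t-s|^{1/2}+|x-y|$.

Fix $r_1,r_2\in(2,\infty)$ with $2/r_1+d/r_2<1$. We allow zero-order terms by assuming

$$|f|+|g|\le\Lambda|u|+F,\qquad |f^0|\le\Lambda|u|+F^0,\tag{3}$$

where $F,F^0\geq 0$ are predictable and $|F|_{\mathbf r}+|F^0|_{\mathbf r/2}<\infty$ a.s.

Let $D\subset\mathbb R^d$ be open, and suppose that for some $\theta\in(0,\frac12]$

$$|B_\rho(x)\setminus D|\ge\theta|B_\rho|\qquad(x\notin D,\ 0<\rho\le1).\tag{4}$$

This includes $D=\mathbb R^d$ and all bounded Lipschitz domains.

Let $O$ be a ball or $\mathbb R^d$. We say that $u$ *solves (1) in $[0,h]\times(D\cap O)$* if it is adapted, has paths in $C([0,h];L^2(O))\cap L^2(0,h;H^1(O))$, and satisfies (1) when tested against $C_c^\infty(D\cap O)$. A solution with zero Dirichlet data is always extended by zero.

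### Results

**Theorem 1 (Hölder continuity).** *Assume (2)–(4). Let $u$ solve (1) in $[0,1]\times(D\cap B_2)$, with $u=0$ on $B_2\setminus D$. Put $Q=[\frac12,1]\times B_1$ and*
$$K=|u|_{(2,2)}+|F|_{\mathbf r}+|F^0|_{\mathbf r/2},$$
*with norms over $(0,1)\times B_2$. There are $c,C>0$, depending only on $d,\nu,\Lambda,\theta,\mathbf r$, such that the following hold.*

*(a) Almost surely $u\in C^c(Q)$. For all $x,y>0$,*
$$\mathbb P\big(\|u\|_{C^c(Q)}>x\big)\le Cy/x+\mathbb P(K\ge y).$$

*(b) For every $p>0$, with $C_p$ depending also on $p$,*
$$\mathbb E\|u\|_{C^{\alpha_p}(Q)}^p\le C_p\,\mathbb EK^p,\qquad \alpha_p=c\,\frac{\log(p+2)}{p+2}.$$

*(c) If $u(0)\in C^{\alpha_0}(B_2)$ a.s., with $\alpha_0\in(0,1]$, then (a) and (b) hold for $Q=[0,1]\times B_1$ after adding $\|u(0)\|_{C^{\alpha_0}(B_2)}$ to $K$. The constants then depend also on $\alpha_0$.*

Global estimates on the torus or on a bounded domain follow by covering. Since the coefficients may be random, the theorem applies to weak solutions of quasilinear equations with coefficients $a(x,u)$, $\sigma(x,u)$ satisfying (2).

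The dependence of the exponent on $p$ cannot be improved, except for the constant.

**Theorem 2 (sharpness).** *Let $u$ solve $du=u_{xx}\,dt+\operatorname{sgn}(x)\,u_x\,dW$ on $\mathbb R$, with $u(0,x)=\tanh x$. Then $|u|\le1$, and for every $p\ge100$,*
$$\mathbb E\|u(1,\cdot)\|^p_{C^\alpha(-1,1)}=\infty\qquad\text{for }\alpha=5\,\frac{\log p}{p}.$$

Regarding $u$ as a function of $x_1$ gives the same example in every dimension.

**Theorem 3 (Harnack inequality).** *Assume (2), and let $u\ge0$ solve (H) in $[0,1]\times B_2$. There is a random variable $\Xi$ such that, almost surely,*
$$\sup_{[1/4,1/2]\times B_{1/2}}u\ \le\ \Xi\inf_{[3/4,1]\times B_{1/2}}u,$$
*and $\mathbb P(\Xi>x)\le Cx^{-c}$ for all $x>0$. Here $c,C>0$ depend only on $d,\nu,\Lambda$.*

No uniform tail bound faster than a power is possible. Indeed, $u=\exp(\lambda(x+W_t)+\lambda^2t/2)$ solves $du=u_{xx}dt+u_xdW$, and the $p$-th moment of $u(\frac12,0)/u(1,0)$ is $e^{p(p-1)\lambda^2/4}$.

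Section 9 gives two applications: a stochastic analogue of the regularity theorem behind Hilbert's nineteenth problem, and a result for equations with jumps.

### The method

The oscillation over a cylinder is not known at the cylinder's initial time, which obstructs the classical iteration. We instead measure the oscillation at a single time, in a weighted norm that records larger scales. This quantity is adapted.

We show that halving the scale multiplies its $p$-th moment by at most $p^{-c}$. For large $p$ this outweighs the factor $2^{d+2}$ by which the number of cylinders grows. Two estimates are needed: an upper bound whose constants do not depend on $p$, and a lower bound that fails with polynomially small probability.

The upper bound combines Moser's iteration with Lenglart's inequality, as in [5], and uses Davies' exponential weights [7]. The lower bound adapts Gross's method of a varying exponent [11], in the reverse range considered by Borell [4]. Deriving Hölder continuity from two-sided Gaussian bounds follows Nash and Fabes–Stroock [9]. Carrying a growth condition through the induction is familiar from nonlocal equations [21].

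## 2. Preliminaries

**Conventions.** Coefficients given on a subset are extended by $a=\nu I$, $b=\sigma=0$. The hypotheses are invariant under translations and under the rescaling $u(\ell^2t,\ell x)$ with $\ell\le1$. This rescaling does not increase $|f|_{\mathbf r}$, $|g|_{\mathbf r}$ or $|f^0|_{\mathbf r/2}$.

The hypotheses also hold under $\mathbb P(\cdot\mid A)$ for $A\in\mathcal F_0$. Hence the estimates below hold conditionally on the initial $\sigma$-field, and finite $\mathcal F_0$-measurable quantities may be assumed bounded.

**Lemma 4 (local Itô formula).** *Let $w$ solve (1) in $[0,h]\times(D\cap O)$, with (3) holding for $w$. Put $A=a\nabla w+f$, $A^0=b\cdot\nabla w+f^0$ and $G=\sigma\nabla w+g$. Let $\varphi$ be Lipschitz with compact support in $[0,h]\times O$, and let $\Psi\in C^2(\mathbb R)$ have bounded second derivative. Assume either*

*(i) $O\subset D$, or*

*(ii) $\Psi=0$ on $(-\infty,0]$ and $w\le0$ on $O\setminus D$.*

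*Then, with $\Psi$ and its derivatives evaluated at $w$,*
$$d\!\int\!\varphi\Psi=\int\!\Big[\Psi\,\partial_t\varphi-\varphi\Psi''\big(A\cdot\nabla w-\tfrac12|G|^2\big)-\Psi'A\cdot\nabla\varphi+\varphi\Psi'A^0\Big]dt+\Big(\int\!\varphi\Psi'G^k\Big)dW^k.$$

*Proof.* Case (i) is the standard mollification argument of [16, 12]; see also [6, Section 3]. Apply the scalar Itô formula to the spatial mollification $w^\varepsilon(t,x)$, multiply by $\varphi$, and integrate by parts.

Locally, $\Psi'(w^\varepsilon)\to\Psi'(w)$ in $L^2_tH^1_x$. It also converges in the dual of $L^{\mathbf r/2}$, which contains $w$ by (7) below. Moreover $\Psi''(w^\varepsilon)\to\Psi''(w)$ boundedly in measure. So all terms converge.

In case (ii), apply (i) to $\varphi\chi_\varepsilon$, where
$$\chi_\varepsilon=1\wedge\big(\varepsilon^{-1}\operatorname{dist}(\cdot,D^c)-1\big)_+.$$
All integrands vanish off $D$, so only the term containing $\nabla\chi_\varepsilon$ needs attention. Let $\Sigma_\varepsilon=\operatorname{supp}\varphi\cap\{0<\operatorname{dist}(x,D^c)<2\varepsilon\}$. That term is at most
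$$C\varepsilon^{-1}\|w_+\|_{L^2(\Sigma_\varepsilon)}\|A\|_{L^2(\Sigma_\varepsilon)}.$$
Cover the strip by balls $B_{3\varepsilon}(y)$, $y\notin D$, with bounded overlap. By (4) and Poincaré's inequality, $\|w_+\|_{L^2(\Sigma_\varepsilon)}\le C\varepsilon\|\nabla w\|_{L^2}$. Since $\|A\|_{L^2(\Sigma_\varepsilon)}\to0$, the term tends to zero. ∎

The proof of (i) also allows $\Psi$ to depend on $t$ in a piecewise $C^1$ way, with $|\partial_t\Psi|\le C(1+y^2)$. This adds the term $\int\varphi\,\partial_t\Psi\,dt$. Only the values of $\Psi$ on an interval containing the range of $w$ matter.

Suppose in addition that $\Psi\ge0$ is convex with $(\Psi')^2\le2\Psi\Psi''$, and that $\varphi$ is the square of a Lipschitz function. Then (2) and Young's inequality give

$$\begin{aligned}d\!\int\!\varphi\Psi+\frac\nu2\int\!\varphi\Psi''|\nabla w|^2dt\le{}&C\!\int\!\Big(|\partial_t\varphi|+\frac{|\nabla\varphi|^2}{\varphi}+\varphi\Big)\Psi\,dt\\&+C\!\int\!\varphi\Big(\Psi''\,(|f|^2+|g|^2)+|\Psi'||f^0|\Big)dt+dM.\end{aligned}\tag{5}$$

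Here $M$ is the stochastic integral in Lemma 4, and **$C=C(\nu,\Lambda)$ does not depend on $\Psi$**.

For $n>2$, define the truncated power $\Psi_{n,R}$ by
$$\Psi_{n,R}''(y)=n(n-1)(y_+\wedge R)^{n-2},\qquad\Psi_{n,R}(0)=\Psi_{n,R}'(0)=0.$$
It satisfies $(\Psi')^2\le2\Psi\Psi''$ because $\Psi''$ is nondecreasing.

Call $\Theta$ *admissible for $u$* if it is nonnegative, convex and $C^2$, with $\Theta,\Theta',\Theta''$ bounded, on an interval containing the range of $u$. If $u$ solves (H) in $O$, then (5) holds for $w=\Theta(u)$ and $\Psi=\Psi_{n,R}$, with zero free terms. To see this, apply Lemma 4 to $\Psi\circ\Theta$ and discard the term containing $\Psi'\Theta''\ge0$.

**Lenglart's inequality** (see [20, Chapter IV, §4]). Let $X,A\ge0$ be adapted nondecreasing processes on $[0,h]$, with $A$ continuous, $X$ left-continuous and $X_0=0$. Suppose that $\mathbb EX_\tau\le\mathbb E[A_\tau1_{\tau>0}]$ for all stopping times $\tau\le h$. Then, for $x,y>0$ and $0<\vartheta<1$,

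$$\mathbb P(X_h>x)\le\frac{\mathbb E(A_h\wedge y)}x+\mathbb P(A_h\ge y),\qquad\mathbb EX_h^\vartheta\le\frac{\vartheta^{-\vartheta}}{1-\vartheta}\,\mathbb EA_h^\vartheta.\tag{6}$$

For the first bound, stop when $A\ge y$. For the second, take $y=\vartheta x$ and integrate against $\vartheta x^{\vartheta-1}dx$.

**Sobolev's inequality.** Let $\mathbf s=(s_1,s_2)$ be the pair of exponents conjugate to $\mathbf r/2$. Then $1/s_1+d/(2s_2)>d/2$. Choose $\chi>1$ so that this remains true for $\chi\mathbf s$. The Gagliardo–Nirenberg and Hölder inequalities give

$$|z|_{2\chi\mathbf s}^2\le C\Big(\sup_t\int z^2+\iint|\nabla z|^2\Big)\tag{7}$$

on $(0,h)\times B_2$, for $z$ vanishing near $\partial B_2$, uniformly in $h\le1$.

## 3. Upper bounds

Put $\kappa=\frac12\max(r_1,r_2)$.

**Lemma 5 (local maximum principle).** *Let $h\le1$. Let $w$ solve (1) in $[0,h]\times(D\cap B_2)$, with (3) holding for $w$ and with $w\le0$ off $D$. Let $\zeta:[0,h]\times B_2\to[0,1]$ be Lipschitz with compact support, and suppose $\zeta(0)w_+(0)=0$. Put*
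$$K_t=|w_+|_{(2,2)}+|F|_{\mathbf r}+|F^0|_{\mathbf r/2},$$
*with norms over $(0,t)\times B_2$. For every $p>0$ and every stopping time $\tau\le h$,*
$$\mathbb E\sup_{(0,\tau)\times B_2}(\zeta^\kappa w_+)^p\le C\,\mathbb EK_\tau^p.$$
*The constant depends only on $p,d,\nu,\Lambda,\mathbf r$ and the Lipschitz constant of $\zeta$. The same bound holds, with $F=F^0=0$, for $w=\Theta(u)$, where $u$ solves (H) in $B_2$ and $\Theta$ is admissible.*

*Proof.* Put $U=\zeta^\kappa w_+$ and $A_n(t)=K_t\vee|U|_{n\mathbf s}$, with the norm over $(0,t)\times B_2$. By (7), $A_{2\chi}(h)<\infty$ a.s.

Suppose $n>2$ and $A_n(h)<\infty$ a.s. Apply (5) with $\varphi=\zeta^{\kappa n}$ and $\Psi=\Psi_{n,R}$. The integrands on its right side are bounded by
$$Cn^2\big(U^{n-2/\kappa}w_+^{2/\kappa}+U^{n-2}F^2+U^{n-1}F^0\big).$$
For $0<e\le2$ we have $|U^{n-e}|_{\mathbf s}\le C|U|_{n\mathbf s}^{n-e}$. Also $|w_+^{2/\kappa}|_{\mathbf r/2}\le CK_t^{2/\kappa}$. By Hölder's inequality, the displayed expression has integral at most $Cn^2A_n(t)^n$.

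Set $Y_t=\int\varphi\Psi$ and $J_t=\int_0^t\!\int\varphi\Psi''|\nabla w|^2$. Then
$$Y_t+\tfrac\nu2J_t\le Cn^2A_n(t)^n+M_t,\qquad\langle M\rangle_t\le C\big(J_t+n^2A_n(t)^n\big)\sup_{s\le t}Y_s.$$
Localizing and taking expectations bounds $\mathbb EJ_\tau$. The Burkholder–Davis–Gundy inequality then gives
$$\mathbb E\Big(\sup_{t\le\tau}Y_t+J_\tau\Big)\le Cn^2\,\mathbb EA_n(\tau)^n.$$
The function $z=(\varphi\Psi)^{1/2}$ satisfies $|\nabla z|^2\le\Psi|\nabla\varphi|^2/\varphi+\varphi\Psi''|\nabla w|^2$. Apply (7) to $z$ and let $R\to\infty$:
$$\mathbb EA_{\chi n}(\tau)^n\le Cn^2\,\mathbb EA_n(\tau)^n.$$
By stopping, $A_{\chi n}(h)<\infty$ a.s. So this inequality holds for every $n=2\chi^j$, $j\ge1$.

Fix such an exponent $n_0\ge2p$. For $n\ge n_0$, apply (6) with $\vartheta=p/n$:
$$\mathbb EA_{\chi n}(\tau)^p\le\frac{(Cn^3/p)^{p/n}}{1-p/n}\,\mathbb EA_n(\tau)^p.$$
The product of these constants over $n=n_0\chi^j$ converges. Hence
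$$\mathbb E\sup_{(0,\tau)\times B_2}U^p\le C\,\mathbb EA_{n_0}(\tau)^p.$$
Finally, interpolation gives $A_{n_0}\le\varepsilon\sup U+C_\varepsilon K$. Stop when $A_{n_0}$ reaches a fixed level, so that both sides are finite. Absorb the term containing $\sup U$, and let the level tend to infinity. ∎

Rescaling gives the following mean value inequality. If $\ell\le1$, $u$ solves (H) in $[t-\ell^2,t]\times B_{2\ell}(x)$, and $\Theta$ is admissible, then

$$\mathbb E\sup_{[t-\ell^2/2,t]\times B_\ell(x)}\Theta(u)^2\le C\ell^{-d-2}\,\mathbb E\int_{t-\ell^2}^t\int_{B_{2\ell}(x)}\Theta(u)^2,\qquad C=C(d,\nu,\Lambda).\tag{8}$$

**Lemma 6 (short times).** *There is $\eta=\eta(d,\mathbf r)>0$ with the following property. Let $h\le\ell^2\le1$. Let $w$ solve (1) in $[s,s+h]\times(D\cap B_{2\ell}(x))$, with $w(s)\le0$ and $w\le0$ off $D$. Then for $p\ge1$,*
$$\Big\|\sup_{[s,s+h]\times B_\ell(x)}w_+\Big\|_p\le C_p\Big(\frac h{\ell^2}\Big)^\eta\Big\|\sup w_++|f|_{\mathbf r}+|g|_{\mathbf r}+|f^0|_{\mathbf r/2}\Big\|_p,$$
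*where the right side is taken over $[s,s+h]\times B_{2\ell}(x)$.*

*Proof.* Rescale to $\ell=1$. Choose $\tilde r_1\in(2,r_1)$ with $2/\tilde r_1+d/r_2<1$. Apply Lemma 5 with the exponents $(\tilde r_1,r_2)$ and a time-independent cutoff. Hölder's inequality in time gives the claim with $\eta=1/\tilde r_1-1/r_1$. ∎

By the variational theory [17], (H) has a unique solution $S_tv_0$ on $\mathbb R^d$ for each $\mathcal F_0$-measurable $v_0\in L^2(\mathbb R^d)$. It depends linearly on $v_0$. From now on,
$$\psi(x)=(|x|-1)_+.$$

**Lemma 7.** *If $v_0\le k$, where $k\ge0$ is $\mathcal F_0$-measurable, then $S_tv_0\le k$. The same holds for the Dirichlet problem in a ball. For $v_0\in L^2\cap L^\infty$, $n\ge4$, $\lambda\ge0$ and $h\le1$,*

$$\mathbb E\sup_{[h/2,h]\times\mathbb R^d}e^{-\lambda\psi}|S_tv_0|^n\le C_1h^{-d/2}e^{C_1\lambda^2h}\,\mathbb E\int e^{-\lambda\psi}|v_0|^n.\tag{9}$$

*The constant $C_1\geq1$ depends only on $d,\nu,\Lambda$.*

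*Proof.* Put $v=Sv_0$. A cutoff at infinity allows us to use $\varphi=e^{-\lambda\psi}$ in (5).

For the first assertion, take $\varphi=1$, $w=v-k$ and $\Psi=\Psi_{3,1}$. Localization and Gronwall's lemma give $\Psi(w)=0$. In a ball, use case (ii) of Lemma 4. In particular, $S$ preserves positivity and contracts the supremum norm.

Since $v$ is bounded, we may now take $\Psi(y)=|y|^n$. This gives
$$\mathbb E\int e^{-\lambda\psi}|v(t)|^n\le e^{C(1+\lambda^2)t}\,\mathbb E\int e^{-\lambda\psi}|v_0|^n.$$
Apply (8) with $\Theta(y)=|y|^{n/2}$ and $\ell=\sqrt h$ on a cover of $\mathbb R^d$ with bounded overlap. On each doubled ball the weight varies by a factor of at most $e^{4\lambda\sqrt h}\le e^{4+\lambda^2h}$. Summing over the balls gives (9). ∎

## 4. A weak Harnack inequality with a negative moment

**Proposition 8.** *There are $\delta\in(0,1)$ and $C_2$, depending only on $d,\nu,\Lambda$, such that the following holds. If $h\le1$ and $u\ge0$ solves (H) in $[0,h]\times B_2$, then*
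$$\mathbb E\Big[\sup_{[h/2,h]\times B_1}u^{-\delta}\,\Big|\,\mathcal F_0\Big]\le e^{C_2/h}\Big(\int_{B_1}u(0)^\delta\Big)^{-1}.$$

*Proof.* Replacing $u$ by $u+\varepsilon$ and using monotone convergence, we may assume $u\ge\varepsilon>0$.

**Step 1: a weight.** Put $N=2/h$ and $\phi(x)=c_N(1-|x|^2/3)_+^N$. Choose $c_N$ so that $\gamma=\phi^2dx$ is a probability measure. Then $\phi^2\ge e^{-CN}$ on $B_{3/2}$.

The Hessian of $-\log\phi^2$ is at least $NI$ on the convex set $\{\phi>0\}$. The Bakry–Émery criterion ([2]; see [3] for measures on convex sets) therefore gives

$$\operatorname{Ent}_\gamma(z^2)\le\frac2N\int|\nabla z|^2d\gamma,\qquad z\in H^1(B_2),\tag{10}$$

where $\operatorname{Ent}_\gamma(Z)=\int Z\log Z\,d\gamma-\int Z\,d\gamma\,\log\int Z\,d\gamma$.

With $\varrho=|x|^2/3<1$,
$$-\Delta\phi=\tfrac23Nc_N(1-\varrho)^{N-2}\big[d(1-\varrho)-2(N-1)\varrho\big].$$
This is nonpositive for $\varrho\ge d/(d+2)$, so $-\Delta\phi\le CN\phi$ almost everywhere. Integration by parts gives
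$$\int z^2|\nabla\phi|^2=-\int z^2\phi\Delta\phi-2\int z\phi\,\nabla z\cdot\nabla\phi.$$
By Young's inequality,

$$\int z^2|\nabla\phi|^2dx\le CN\int z^2d\gamma+4\int|\nabla z|^2d\gamma.\tag{11}$$

**Step 2: an exponent that passes through zero.** Let $q=q_t$ decrease linearly from $\delta$ to $-\delta$ on $[0,h/4]$, and remain equal to $-\delta$ afterwards. Thus $|\dot q|\le4\delta N$. Define
$$L_t=\frac1{q}\log\int u(t)^{q}\,d\gamma.$$
There is no singularity at $q=0$. Indeed,
$$L=q^{-1}\log(1+qI),\qquad I=\int\Psi(q,u)\,d\gamma,\qquad\Psi(q,y)=\int_1^yz^{q-1}dz,$$
and both functions are smooth across $q=0$. Lemma 4 applies to $I$, and the scalar Itô formula then applies to $L$.

Put
$$\mu_t=\frac{u^q\,\gamma}{\int u^qd\gamma},\qquad\xi=\nabla\log u,\qquad\mathcal D_t=\int|\xi|^2d\mu_t,\qquad\mathcal E_t=\frac{\operatorname{Ent}_\gamma(u^q)}{q^2\int u^qd\gamma}.$$
The quantity $\mathcal E$ is the derivative of $L$ with respect to $q$ at fixed $u$. We obtain
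$$\begin{aligned}dL={}&\dot q\,\mathcal E\,dt+\int\Big[(1-q)\big(a\xi\cdot\xi-\tfrac12|\sigma\xi|^2\big)-2a\xi\cdot\frac{\nabla\phi}\phi+b\cdot\xi\Big]d\mu_t\,dt\\&+dM-\frac q2\,d\langle M\rangle,\end{aligned}$$
where
$$dM=\Big(\int\sigma^k\cdot\xi\,d\mu_t\Big)dW^k,\qquad d\langle M\rangle\le\Lambda^2\mathcal D\,dt.$$
Taking $z=u^{q/2}$ in (10) and (11) gives, for almost every $t$,
$$0\le\mathcal E\le\frac{\mathcal D}{2N},\qquad\int\frac{|\nabla\phi|^2}{\phi^2}\,d\mu_t\le CN+\delta^2\mathcal D.$$
The drift of $L$ is therefore at least
$$\Big[(1-\delta)\nu-2\delta-2\Lambda\delta-\tfrac12\Lambda^2\delta\Big]\mathcal D-C\sqrt{N\mathcal D}.$$
Choose $\delta\le\nu/\Lambda^2$ so small that the bracket is at least $3\nu/4$. Then
$$dL\ge\big(\tfrac\nu2\mathcal D-CN\big)dt+dM.$$
Since $Nh=2$, it follows that
$$e^{-\delta(L_t-L_0)}\le C\exp\big(-\delta M_t-\tfrac12\delta^2\langle M\rangle_t\big).$$
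The exponential on the right is a supermartingale. Thus, for $t\in[h/4,h]$,

$$\mathbb E\Big[\int u(t)^{-\delta}d\gamma\,\Big|\,\mathcal F_0\Big]\le C\Big(\int u(0)^\delta d\gamma\Big)^{-1}.\tag{12}$$

**Step 3: the supremum.** Apply (8), conditionally on $\mathcal F_0$, with $\Theta(y)=y^{-\delta/2}$ and $\ell=\sqrt h/4$. At most $Ch^{-d/2}$ of the smaller cylinders cover $[h/2,h]\times B_1$, and the larger cylinders lie in $[h/4,h]\times B_{3/2}$. Now use (12) and the bound $\phi^2\ge e^{-CN}$ on $B_{3/2}$. The powers of $h$ are absorbed into $e^{C_2/h}$. ∎

## 5. Decay of the oscillation

Fix
$$\varepsilon_1=\frac1{640\,C_1},\qquad\varepsilon_0=\frac{\delta}{2(C_2/\varepsilon_1+2)}.$$
For $p\ge p_0$ put

$$m=\varepsilon_0\log p,\qquad\beta=\frac mp,\qquad h_p=\frac{\varepsilon_1}m.\tag{13}$$

Here $p_0$ is a large constant depending only on the parameters in Theorem 1. We will increase it finitely many times, using that $m\to\infty$ and $\beta,h_p\to0$ as $p\to\infty$.

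The weighted norm at scale $\rho$ is
$$[v]_\rho=\sup_{x\in\mathbb R^d}e^{-\beta\psi(x/\rho)}|v(x)|.$$

**Proposition 9 (one step).** *Let $v_0\in L^2\cap L^\infty$ be $\mathcal F_0$-measurable, and put $v=S_{h_p}v_0$. Then*
$$\Big\|\inf_{k\in\mathbb R}[v-k]_{1/2}\Big\|_p\le e^{-\beta/6}\,\big\|[v_0]_1\big\|_p.$$
*If $v_0\ge0$ and $|\{v_0=0\}\cap B_1|\ge\theta|B_1|$ a.s., the same bound holds with $k=0$ in place of the infimum.*

*Proof.* By linearity and conditioning, assume $[v_0]_1=1$. For the first assertion, change the sign of $v_0$ on an $\mathcal F_0$-measurable event if necessary. In both cases we may then assume that
$$\Gamma=\{v_0\le0\}\cap B_1\quad\text{satisfies}\quad|\Gamma|\ge\theta|B_1|.$$
Since $-1\le v_0\le0$ on $\Gamma$, we also have $[v_0+1_\Gamma]_1\le1$. Put
$$\tilde v=S_{h_p}(v_0+1_\Gamma),\qquad Z=\sup_{\mathbb R^d}e^{-2\beta\psi}\big(|v|\vee|\tilde v|\big).$$
Apply (9) with $n=2p$ and $\lambda=4m$. For large $p$,

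$$\mathbb EZ^{2p}\le2C_1h_p^{-d/2}e^{m/40}\int e^{-2m\psi}\le e^{m/20}.\tag{14}$$

Hence $\mathbb P(Z>e^{\beta/4})\le e^{-9m/20}$.

For large $p$ we have $\beta\le p^{-1/2}=e^{-m/(2\varepsilon_0)}$. Proposition 8 gives
$$\mathbb P\Big(\inf_{B_1}S_{h_p}1_\Gamma<\beta\Big)\le\frac{\beta^\delta e^{C_2m/\varepsilon_1}}{\theta|B_1|}\le\frac{e^{-2m}}{\theta|B_1|}\le e^{-m}.$$
Therefore the event
$$\mathcal G=\Big\{Z\le e^{\beta/4},\ \inf_{B_1}S_{h_p}1_\Gamma\ge\beta\Big\}$$
satisfies $\mathbb P(\mathcal G^c)\le2e^{-9m/20}$.

*On $\mathcal G$.* Since $v=\tilde v-S_{h_p}1_\Gamma$, we have
$$-e^{\beta/4}\le v\le e^{\beta/4}-\beta\quad\text{on }B_1.$$
For $|x|\ge1$ we have $\psi(2x)=2\psi(x)+1$. Treating these two regions separately,
$$[v+\beta/2]_{1/2}\le\max\Big\{e^{\beta/4}-\tfrac\beta2,\ \big(e^{\beta/4}+\tfrac\beta2\big)e^{-\beta}\Big\}=1-\tfrac\beta4+O(\beta^2)\le e^{-\beta/5}.$$
If $v_0\ge0$, then $0\le v\le v+\beta/2$, so the same bound holds for $[v]_{1/2}$.

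*On $\mathcal G^c$.* Since $\psi(2x)\ge2\psi(x)$, we have $[v]_{1/2}\le Z$. By (14) and the Cauchy–Schwarz inequality, $\mathbb E[Z^p1_{\mathcal G^c}]\le\sqrt2\,e^{-m/5}$.

In both assertions, the required $p$-th moment is thus at most $(1+\sqrt2)e^{-m/5}\le e^{-m/6}$. ∎

**Proposition 10.** *Let $u$ solve (1) in $[0,1]\times(D\cap B_2)$ and vanish off $D$. Suppose that $B_2\subset D$ or that $0\notin D$. Put*
$$H=\sup|u|+|f|_{\mathbf r}+|g|_{\mathbf r}+|f^0|_{\mathbf r/2},$$
*taken over $[0,1]\times B_2$. For $p\ge p_0$ and $\rho\le1$,*
$$\big\|\operatorname{osc}_{B_\rho}u(1)\big\|_p\le C_p\,\rho^{\beta/6}\|H\|_p.$$

*Proof.* Assume $\|H\|_p<\infty$. Put $\rho_j=2^{-j}$ and fix $n$. Define $t_0<\dots<t_n=1$ by $t_{j+1}-t_j=h_p\rho_j^2$. Then $t_0\ge1-\frac43h_p\ge0$.

*Interior case: $B_2\subset D$.* Put
$$N_j=\inf_k\big[(u(t_j)-k)1_{B_2}\big]_{\rho_j}.$$
Let $k_j$ be the smallest minimizer with $|k_j|\le\sup|u(t_j)|$. It is $\mathcal F_{t_j}$-measurable. Let $v$ solve (H) on $\mathbb R^d$, starting at time $t_j$ from $(u(t_j)-k_j)1_{B_2}$. Lemma 7 gives $|v|\le2H$.

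By Proposition 9 at scale $\rho_j$, the quantity $\tilde N=\inf_k[v(t_{j+1})-k]_{\rho_{j+1}}$ satisfies
$$\|\tilde N\|_p\le e^{-\beta/6}\|N_j\|_p.$$
This infimum is attained at some $\tilde k$ with $|\tilde k|\le2H$.

The difference $w=u-k_j-v$ solves (1) in $B_2$, vanishes at time $t_j$, and satisfies $|w|\le4H$. Put $e_j=\sup_{B_1}|w(t_{j+1})|$. Lemma 6, applied to $\pm w$ with $\ell=1$, gives
$$\|e_j\|_p\le C_p4^{-\eta j}\|H\|_p.$$
Use the constant $k_j+\tilde k$ in the definition of $N_{j+1}$. Treating $B_1$ and $B_2\setminus B_1$ separately gives
$$N_{j+1}\le\tilde N+e_j+4He^{-\beta(2^{j+1}-1)}.$$
Consequently,

$$\|N_{j+1}\|_p\le e^{-\beta/6}\|N_j\|_p+C_p4^{-\eta j}\|H\|_p.\tag{15}$$

*Boundary case: $0\notin D$.* Put $N_j=[u(t_j)1_{B_2}]_{\rho_j}$, and start $v$ from $|u(t_j)|1_{B_2}$. By (4), the second assertion of Proposition 9 applies at scale $\rho_j$.

Since $v\ge0$, both functions $\pm u-v$ are nonpositive off $D$ and at time $t_j$. By Lemma 6, $|u(t_{j+1})|\le v(t_{j+1})+e_j$ on $B_1$, where $e_j$ satisfies the same bound as before. So (15) holds again.

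*Conclusion.* We have $N_0\le H$, and $4^{-\eta}<e^{-\beta/6}$ for large $p$. Iterating (15),
$$\|N_n\|_p\le C_pe^{-\beta n/6}\|H\|_p\le C_p\rho_n^{\beta/6}\|H\|_p.$$
Finally, $\operatorname{osc}_{B_{\rho_n}}u(1)\le2N_n$. ∎

## 6. Proof of Theorem 1

For (a) and (b), put $t_*=\frac14$ and $I=[\frac12,1]$. For (c), put $t_*=0$ and $I=[0,1]$.

Define $K_t$ like $K$, using the time interval $(0,t)$. Define $H_t$ like $H$ in Proposition 10, using $[t_*,t]\times B_{3/2}$. In case (c), both quantities also include $\|u(0)\|_{C^{\alpha_0}}$.

Apply Lemma 5 to $\pm u$, or in case (c) to $\pm u-\sup|u(0)|$. Together with (3), this gives

$$\mathbb E\big[H_\tau^p1_{\tau>t_*}\big]\le C_p\,\mathbb E\big[K_\tau^p1_{\tau>0}\big]\tag{16}$$

for every stopping time $\tau\le1$.

**Step 1: large moments.** We show that every solution on $[t_*,1]\times(D\cap B_{3/2})$ that vanishes off $D$ satisfies

$$\big\|\,\|u\|_{C^{\beta/50}(I\times B_1)}\big\|_p\le C_p\|H_1\|_p\qquad(p\ge p_0).\tag{17}$$

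We may assume $\|H_1\|_p=1$. Take $p_0$ so large that $\beta\le\eta$, that $m\ge48(d+2)$, and in case (c) that $\beta\le\alpha_0$. Time intervals below are cut off at $1$.

Let $x\in B_1$, $t\in I$, $R\le\frac14$ and $h\le R^2$. Apply Lemma 6 to
$$u-\sup_{B_{2R}(x)}u(t)\qquad\text{and}\qquad\inf_{B_{2R}(x)}u(t)-u.$$
Both functions are nonpositive a.e. on $B_{2R}(x)\setminus D$. We obtain

$$\big\|\operatorname{osc}_{[t,t+h]\times B_R(x)}u\big\|_p\le\big\|\operatorname{osc}_{B_{2R}(x)}u(t)\big\|_p+C_p(h/R^2)^\eta.\tag{18}$$

Next we claim that, for $\ell\le\frac1{16}$,

$$\big\|\operatorname{osc}_{B_{\ell^3}(x)}u(t)\big\|_p\le C_p\ell^{\beta/6}.\tag{19}$$

There are three cases.

1. Suppose $t-t_*\ge\ell^2$ and $B_{2\ell^2}(x)\subset D$. Use Proposition 10 at scale $\ell^2$, centred at $x$, with $\rho=\ell$.
2. Suppose $t-t_*\ge\ell^2$ and there is $y\in B_{2\ell^2}(x)\setminus D$. Use Proposition 10 at scale $\ell$, centred at $y$, with $\rho=3\ell$.
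3. Suppose $t-t_*<\ell^2$, which happens only in case (c). Use (18) from time $0$, with $h=\ell^2$ and $R=\sqrt\ell$. The resulting bound is $C_p(\ell^{\alpha_0/2}+\ell^\eta)$.

This proves (19). Combine it with (18) for $R=\ell^3/2$ and $h=\ell^8$. Writing $\rho=\ell^4$, we get
$$\big\|\operatorname{osc}_{[t,t+\rho^2]\times B_\rho(x)}u\big\|_p\le C_p\rho^{\beta/24}.$$

There is a family of at most $C\rho^{-d-2}$ such cylinders in which every pair of points of $I\times B_1$ at parabolic distance at most $\rho/2$ shares a cylinder. The largest oscillation over this family has $L^p(\Omega)$-norm at most
$$C_p\,\rho^{\beta/24-(d+2)/p}\le C_p\,\rho^{\beta/48}.$$
Multiply by $\rho^{-\beta/50}$ and sum over small dyadic $\rho$. Pairs at larger distance are controlled by $\sup|u|$. This proves (17).

Since $\beta=\varepsilon_0(\log p)/p$, (16) and (17) prove the moment bound for $p\ge p_0$.

**Step 2: localization.** Let $\alpha$ be the value of $\beta/50$ at $p=p_0$. Let $X_t\in[0,\infty]$ be the essential $C^\alpha$-norm of $u$ on $(I\cap[0,t))\times B_1$, taken to be zero if this set is empty.

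Given a stopping time $\tau\le1$, define $\tilde u$ on $[t_*,1]\times B_{3/2}$ as follows. On $\{\tau\le t_*\}$, set $\tilde u=0$. Otherwise, let $\tilde u=u$ until time $\tau$. After $\tau$, continue by the heat semigroup of the form
$$\nu\int|\nabla v|^2\quad\text{on}\quad\{v\in H^1(B_{3/2}):v=0\text{ off }D\}.$$
This is a Dirichlet form, so the semigroup contracts the supremum norm. After time $\tau$, the process $\tilde u$ solves (1) with $a=\nu I$ and all other terms zero.

Applying (17) to $\tilde u$, and then (16), gives
$$\mathbb EX_\tau^{p_0}\le C\,\mathbb E\big[K_\tau^{p_0}1_{\tau>0}\big].$$
The process $K$ is continuous and finite. The first inequality in (6) gives the tail bound in (a), and in particular $X_1<\infty$ a.s. The second gives $\mathbb EX_1^p\le C_p\mathbb EK^p$ for $p<p_0$.

Thus $u$ agrees a.e. with a Hölder function. Since $u$ is continuous in $L^2$, the two agree at every time. Choosing $c$ sufficiently small completes the proof. ∎

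## 7. Proof of Theorem 2

On $x>0$ the equation is of the type studied by Krylov [15]. The rate $\log p$ is suggested by the Brownian pursuit exponents of Kesten [14] and Li–Shao [19]. We give a direct proof.

The solution is $\tanh x$ plus a variational solution on $\mathbb R$ with free terms in $L^2$. The argument of Lemma 7 gives $|u|\le1$. By uniqueness, $u$ is odd in $x$.

Put $V=\sqrt{2\log p}\ge3$ and $\mu=(\log p)/p$. For $\rho\in(0,\frac12)$, set
$$s(t)=1+\rho^2-t,\qquad\vartheta_t=V/\sqrt{s(t)}.$$
Define a probability measure $\tilde{\mathbb P}$ by the density
$$\mathcal R=\exp\Big(\int_0^1\vartheta\,dW-\tfrac12\int_0^1\vartheta^2dt\Big).$$
Then

$$\|\mathcal R\|_{p/(p-1)}=\exp\Big(\frac1{2(p-1)}\int_0^1\vartheta^2dt\Big)\le2\rho^{-2\log p/(p-1)}.\tag{20}$$

By Girsanov's theorem, under $\tilde{\mathbb P}$ the equation gains the drift $\vartheta_t\operatorname{sgn}(x)u_x$. Its coefficient is bounded and deterministic, so the usual energy estimate allows us to take expectations. Thus $\bar u=\tilde{\mathbb E}u$ is a weak solution of
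$$\bar u_t=\bar u_{xx}+\vartheta_t\bar u_x\quad(x>0),\qquad\bar u(t,0)=0,\qquad\bar u(0,x)=\tanh x.$$

Define $\Phi(0)=0$ and $\Phi'(y)=(e^{-Vy/2}-1/p)_+$. We claim that

$$\Phi''+(V-y/2)\Phi'+\mu\Phi\ge0\quad\text{for a.e. }y>0.\tag{21}$$

For $y>V$, the function $\Phi$ is a positive constant. For $0<y<V$, the left side equals
$$\frac{V-y}2\,\Phi'-\frac V{2p}+\mu\Phi.$$
If $y\le V/2$, then $\Phi'\ge p^{-1/2}-p^{-1}\ge2/p$, so the first two terms have a nonnegative sum. If $V/2\le y<V$, then
$$\Phi(y)\ge\Phi(V/2)=V^{-1}\big(2-2p^{-1/2}-\mu\big)\ge V^{-1},$$
and $\mu/V=V/(2p)$. This proves (21).

By (21), the function
$$\underline u(t,x)=\tfrac14\,s(t)^\mu\,\Phi\big(x/\sqrt{s(t)}\big)$$
is a bounded subsolution vanishing at $x=0$. Since $\Phi(y)\le y\wedge1$, we have $\underline u(0,x)\le\tanh x$. Testing against $e^{-x}(\underline u-\bar u)_+$ and applying Gronwall's lemma gives $\underline u\le\bar u$.

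Let $X=\|u(1,\cdot)\|_{C^\alpha(-1,1)}$. By oddness, $|u(1,x)|\le X|x|^\alpha$ on $(-1,1)$. For a.e. $x\in(\rho,2\rho)$, Hölder's inequality and (20) give
$$\tfrac14\Phi(1)\rho^{2\mu}\le\bar u(1,x)\le2(2\rho)^\alpha\rho^{-2\log p/(p-1)}\|X\|_p.$$
Since $\alpha=5\mu>2\mu+2\log p/(p-1)$, letting $\rho\to0$ shows that $\|X\|_p=\infty$. ∎

## 8. Proof of Theorem 3

Replacing $u$ by $u+\varepsilon$ and using Fatou's lemma, we may assume $u\ge\varepsilon>0$. Put
$$u_*=\inf_{[3/4,1]\times B_{1/2}}u,\qquad Y_s=\int_{B_1}\big(u(s)/u_*\big)^\delta.$$
Proposition 8 on $[s,1]$ gives $\mathbb EY_s\le C$ for every $s\le\frac12$.

For $n\ge6$, put $\ell=2^{-n}$, $h=\ell^4$, and
$$Q_n=[\tfrac18+\ell,\tfrac12]\times B_{3/4-8\ell},\qquad M_n=\sup_{Q_n}u.$$
Each $Q_n$ contains $[\frac14,\frac12]\times B_{1/2}$. By Lemma 5, $\sup_nM_n<\infty$ a.s.

Cover $Q_n$ by at most $C\ell^{-d-4}$ cylinders $[s+h/2,s+h]\times B_\ell(y)$ such that $[s,s+h]\times B_{3\ell}(y)\subset Q_{n+1}$. Fix one of them and write $B=B_{2\ell}(y)$. Define two solutions of (H), both starting at time $s$:

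- $v$ is the solution on $\mathbb R^d$ with $v(s)=u(s)1_B$;
- $z$ is the solution in $B$ with zero Dirichlet data and $z(s)=1_B$.

By Lemma 7, $v\ge0$ and $0\le z\le1$. We claim that

$$u\le v+M_{n+1}(1-z)\quad\text{on }[s,s+h]\times B.\tag{22}$$

For rational $k>0$, let
$$\tau=\inf\big\{t\ge s:\|(u(t)-k)_+\|_{L^2(B_{3\ell}(y))}>0\big\}.$$
Before time $\tau$, the function $w=u-v-k(1-z)$ is nonpositive on $B_{3\ell}(y)\setminus B$. In $B$ it solves (H) and starts from zero. Apply (5) with $D=B$, $\Psi=\Psi_{3,1}$ and $\varphi=1$ on $B$. Gronwall's lemma gives $w\le0$ on $B$ up to time $\tau$. On $\{M_{n+1}\le k\}$ we have $\tau\ge s+h$. Taking the infimum over rational $k>M_{n+1}$ proves (22).

Set
$$e=\sup_{[s,s+h]\times B_\ell(y)}(1-z),\qquad T=\Big(\int_Bu(s)^4\Big)^{-1}\sup_{[s+h/2,s+h]\times\mathbb R^d}v^4.$$
Lemma 6, with any fixed admissible $\mathbf r$, gives $\|e\|_p\le C_p\ell^{2\eta}$ for every $p\geq1$. The conditional form of (9) gives $\mathbb ET\le C\ell^{-2d}$. By Markov's inequality, each of the bounds
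$$e\le\ell^\eta,\qquad T\le\ell^{-3d-5},\qquad Y_s\le\ell^{-d-5}$$
fails with probability at most $C\ell^{d+5}$. Outside an event of probability $C2^{-n_0}$, they therefore hold for all cylinders at all levels $n\ge n_0$.

Work outside this event, and put $U_n=M_n/u_*$. Since $\int_B(u(s)/u_*)^4\le Y_sU_{n+1}^{4-\delta}$, (22) and Young's inequality give
$$U_n\le2^{(d+3)n}U_{n+1}^{1-\delta/4}+2^{-\eta n}U_{n+1}\le2^{1-\eta n}U_{n+1}+2^{Nn},$$
where $N=4(d+3+\eta)/\delta$.

For all sufficiently large $n_0$ we have $2^{1-\eta n_0}\le2^{-N-1}$. Since $\sup_nU_n<\infty$, iteration gives $U_{n_0}\le2^{Nn_0+1}$. Hence the ratio $\Xi=u_*^{-1}\sup_{[1/4,1/2]\times B_{1/2}}u$ satisfies
$$\mathbb P\big(\Xi>2^{Nn_0+1}\big)\le C2^{-n_0}.$$
This proves the theorem with $c=1/N$. ∎

## 9. Two applications

The first application is a stochastic parabolic analogue of the $C^{1,\alpha}$ theorem that solved Hilbert's nineteenth problem. It needs Theorem 1 for merely measurable $\sigma$.

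**Corollary 11.** *Let $\mathcal A:\mathbb R^d\to\mathbb R^d$ and $\mathcal B:\mathbb R^d\to\ell^2$ be $\Lambda$-Lipschitz, and suppose that for all $\xi,\xi'$,*
$$\big(\mathcal A(\xi)-\mathcal A(\xi')\big)\cdot(\xi-\xi')-\tfrac12|\mathcal B(\xi)-\mathcal B(\xi')|^2\ge\nu|\xi-\xi'|^2.$$
*Let $u$ be a weak solution in $[0,1]\times B_3$ of*
$$du=\operatorname{div}\mathcal A(\nabla u)\,dt+\mathcal B^k(\nabla u)\,dW^k.$$
*With $Q=[\frac12,1]\times B_1$, we have $\nabla u\in C^c(Q)$ a.s., and for all $p>0$,*
$$\mathbb E\|\nabla u\|^p_{C^{\alpha_p}(Q)}\le C_p\,\mathbb E\|\nabla u\|^p_{L^2((0,1)\times B_3)}.$$

*Proof.* A spatial difference quotient $v$ of $u$, with step less than $1$, solves $dv=\operatorname{div}A\,dt+G^kdW^k$ in $B_2$. Here
$$|A|,|G|\le\Lambda|\nabla v|,\qquad A\cdot\nabla v-\tfrac12|G|^2\ge\nu|\nabla v|^2.$$
Where $\nabla v\ne0$, put $e=\nabla v/|\nabla v|$ and $\hat A=A/|\nabla v|$, and define
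$$a=(\hat A\cdot e)I+\hat A\otimes e-e\otimes\hat A,\qquad\sigma^k=\frac{G^k}{|\nabla v|}\,e.$$
Elsewhere put $a=\nu I$ and $\sigma=0$. Then $a\nabla v=A$ and $\sigma\nabla v=G$. Moreover (2) holds, with $|a|$ the operator norm.

Theorem 1 applies uniformly in the step, with $K\le\|\nabla u\|_{L^2((0,1)\times B_3)}$. Let the step tend to zero along a sequence. Both conclusions follow from Fatou's lemma and lower semicontinuity of Hölder norms. ∎

The second application concerns the jump equations of [12]. Let $\tilde\pi$ be a compensated Poisson random measure with characteristic measure $\mu$ on $Z$. As in [12], let $\mathbb L_{r,2}$ be the space of predictable functions $\mathsf h$ such that
$$\mathbb E\int_0^1\!\int_{\mathbb R^d}\|\mathsf h(t,x,\cdot)\|^r_{L^r(\mu)\cap L^2(\mu)}\,dx\,dt<\infty.$$

**Corollary 12.** *Assume (2) and (3). Add the term $\int_Z\mathsf h\,\tilde\pi(dz,dt)$ to (1), where $\mathsf h,\nabla\mathsf h\in\mathbb L_{r_2,2}$. Let $u$ be a weak solution in $[0,1]\times B_2$ that is càdlàg in $L^2(B_2)$ and lies in $L^2(0,1;H^1(B_2))$. Then, for a deterministic $\alpha>0$, the process $u$ is a.s. càdlàg on $[\frac12,1]$ with values in $C^\alpha(B_1)$.*

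*Proof.* Apply [12, Lemma 4.3] to $\mathsf h$ and $\nabla\mathsf h$. It shows that $J_t=\int_0^t\int_Z\mathsf h\,\tilde\pi(dz,ds)$ is càdlàg with values in $W^{1,r_2}(\mathbb R^d)\subset C^{1-d/r_2}$.

The difference $u-J$ solves (1) with free terms
$$f+a\nabla J,\qquad g+\sigma\nabla J,\qquad f^0+b\cdot\nabla J.$$
These satisfy (3) for $u-J$, after enlarging $F$ and $F^0$. The process $u-J$ is càdlàg in $L^2$ and, by the equation, weakly continuous. It is therefore continuous in $L^2$, and Theorem 1(a) applies to it. ∎
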